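\documentclass[12pt]{article}
\usepackage[reqno]{amsmath}
\usepackage{amssymb,amsthm,enumerate}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand\cB{{\mathcal B}}
\newcommand\cD{{\mathcal D}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cP{{\mathcal P}}
\newcommand\cT{{\mathcal T}}
\newcommand\cW{{\mathcal W}}
\newcommand\cX{{\mathcal X}}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\supp}{supp}

\title{A transfer theorem for intersecting families of permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S(n)$ denote the group of permutations of $\{1,\dots,n\}$. To each subset $F$ of $S(n)$ we attach a simplicial complex that has at least $|F|$ maximal chains and inherits every requirement that members of $F$ agree on prescribed patterns of points. It follows that, at the cost of one extra point, any such family can be replaced by one at least as large in which the required agreements occur at common fixed points. Ellis, Friedgut and Pilpel conjectured that a Frankl family is always a largest $t$-intersecting subset of $S(n)$. This is known when $n$ exceeds an unspecified constant. We prove that the conjectured bound is correct to within a factor of three for all $n$ and $t$, and that it is exact whenever $n\ge16(n-t)^2$.
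\end{abstract}

\section{Introduction}

Most intersection theorems for sets are proved by compression. The natural compression for permutations does not preserve intersection, and so the corresponding problems have been attacked by other means. In this paper we give a direct passage from permutations to sets. It applies for every $n$, to any number of families, and to any pattern of agreement.

Write $[n]=\{1,\dots,n\}$ and let $S(n)$ be the group of permutations of $[n]$. A family $F\subseteq S(n)$ is \textsl{$t$-intersecting} if any two of its members agree on at least $t$ points. Deza and Frankl~\cite{DF} showed that $|F|\le(n-1)!$ when $t=1$. The extremal families were found by Cameron and Ku~\cite{CK} and by Larose and Malvenuto~\cite{LM}. Godsil and Meagher~\cite{GM} gave an algebraic proof, and asked both for an extension to larger $t$ and for a general theory of such results.

For larger $t$ the natural candidates are the \textsl{Frankl families}
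\[
F_k(n,t)=\{\sigma\in S(n):\sigma\text{ moves at most $k$ points of }[t+2k]\},
\]
where $0\le k\le(n-t)/2$. Let $M(n,t)$ be the largest of their sizes. A \textsl{translate} of $F$ is a family $\pi F\rho$ with $\pi,\rho\in S(n)$.

\begin{conj}[Ellis, Friedgut and Pilpel~\cite{EFP}]\label{conj:efp}
Let $1\le t\le n$. A $t$-intersecting family in $S(n)$ has at most $M(n,t)$ members, and only translates of Frankl families attain this bound.
\end{conj}

The conjecture was proved in~\cite{EFP} for $n$ large in terms of $t$, and the bound for $t=2$ is due to Meagher and Razafimahatratra~\cite{MR}. For large $n$ the range of $t$ was widened in a series of papers, including \cite{KZ,KLMS,Kup,Sae}, which led to the following result.

\begin{theorem}[Keller, Kupavskii, Lifshitz and Sheinfeld~\cite{KKLS}]\label{thm:kkls}
There is a constant $n_0$ such that Conjecture~\ref{conj:efp} holds for all $t$ when $n>n_0$.
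\end{theorem}

Its proof uses spread approximations, and is asymptotic. Our main result is an inequality that holds for an arbitrary family of permutations. Let $\agr(\sigma_1,\dots,\sigma_s)$ be the set of points on which $\sigma_1,\dots,\sigma_s$ all agree. A \textsl{complex} is a family of sets closed under taking subsets, and its \textsl{facets} are its maximal members.

\begin{theorem}\label{thm:transfer}
To every $F\subseteq S(n)$ one can assign a complex $\cD(F)$ on $[n]$ so that:
\begin{enumerate}[(a)]
\item $|F|\le\sum|U|!$, where the sum is over the facets $U$ of $\cD(F)$;
\item if $s\ge2$, $F_1,\dots,F_s\subseteq S(n)$ and $U_j\in\cD(F_j)$ for each $j$, then there are $\sigma_j\in F_j$ such that $\agr(\sigma_1,\dots,\sigma_s)$ is disjoint from $U_1\cup\dots\cup U_s$.
\end{enumerate}
\end{theorem}

The sum in (a) counts the maximal chains of $\cD(F)$. Equality holds when $F$ is the pointwise stabiliser of $t$ points, since (b) then confines $\cD(F)$ to the other $n-t$ points. In Section~\ref{sec:fixed} we deduce that, for any pattern of agreement, families defined by fixed points are optimal up to a factor of three and an additive term $n$. To our knowledge this is new even for large $n$. For $t$-intersecting families we obtain the following.

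\begin{theorem}\label{thm:main}
Let $1\le t\le n$ and let $F\subseteq S(n)$ be $t$-intersecting. Then:
\begin{enumerate}[(a)]
\item $|F|\le3M(n,t)$ and $|F|\le M(n+1,t)$;
\item if $n\ge16(n-t)^2$, then $|F|\le M(n,t)$, with equality only if $F$ is a translate of a Frankl family.
\end{enumerate}
\end{theorem}

This falls short of Conjecture~\ref{conj:efp}, which we do not prove in full. For $n>n_0$, Theorem~\ref{thm:kkls} is stronger than Theorem~\ref{thm:main}. The gain in Theorem~\ref{thm:main} is that part (a) has no exceptions and part (b) has an explicit threshold.

The proof of Theorem~\ref{thm:transfer} merges the values $1,\dots,n$ into a single symbol, one at a time. When two words would collide, we give up a position and are repaid in weight. This is in the spirit of the inductive proof of the Sauer--Shelah lemma~\cite{Sau,She}. It differs from the fixing operation of Cameron and Ku, which Meagher and Purdy~\cite{MP} used for permutations with common cycles, in that the intermediate objects are not permutations. We solve the resulting problem on weighted sets by the generating set and pushing--pulling methods of Ahlswede and Khachatrian~\cite{AK1,AK2}, following the arrangement of Filmus~\cite{Fil}.

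We write $U+i$ and $U-i$ for $U\cup\{i\}$ and $U\setminus\{i\}$.

\section{Merging Symbols}

In this section we prove Theorem~\ref{thm:transfer}. For $0\le c\le n$, a \textsl{$c$-word} is a word of length $n$ over the alphabet
\[
\{*,\,0,\,c+1,\dots,n\}
\]
in which each of $c+1,\dots,n$ occurs exactly once. Let $U(w)$ be the set of positions of $*$ in $w$. The $0$-words are the permutations, and an $n$-word is determined by $U(w)$. For words, $\agr(w_1,\dots,w_s)$ denotes the set of positions in which all the words have the same symbol, other than $*$.

A family $\cW$ of $c$-words is \textsl{closed} if changing a $*$ to $0$ in a member always gives a member. A member is \textsl{maximal} if it does not arise from another member in this way. The \textsl{weight} of $\cW$ is the sum of $|U(w)|!$ over its maximal members. Thus a family of permutations is closed, and its weight is its size.

Let $\cW$ be a closed family of $c$-words with $c<n$. Put $z=c+1$, and let $p(w)$ be the position of $z$ in $w$. We call $w'\in\cW$ a \textsl{partner} of $w\in\cW$ if each of $z+1,\dots,n$ has the same position in both words, and
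\[
p(w')\ne p(w),\qquad U(w)\subseteq U(w')+p(w').
\]
This relation need not be symmetric. The \textsl{image} of $w$ is the word obtained by changing $z$ to $*$ if $w$ has a partner, and to $0$ if it has none. Let $\cW'$ be the smallest closed family of $(c+1)$-words that contains all the images.

\begin{lemma}\label{lem:weight}
The weight of $\cW'$ is at least the weight of $\cW$.
\end{lemma}

\begin{proof}
It is enough to prove this for the words in which $z+1,\dots,n$ occupy given positions. We record such a member $w$ of $\cW$ as the pair $(p(w),U(w))$, and such a member $v$ of $\cW'$ as the set $U(v)$. The image of $(i,U)$ is then $U+i$ or $U$. Let $\cP$ be the set of images of pairs that have a partner.

First let $(i,U)$ be a maximal pair with no partner, and suppose that $U$ is contained in the image of $(i',U')$. Then $U\subseteq U'+i'$. Since $(i',U')$ is not a partner of $(i,U)$, we have $i'=i$. Hence $U\subseteq U'$, and $U=U'$ by maximality. So $U$ is a maximal member of $\cW'$, it is the image of no other pair, and it is not in $\cP$. These pairs therefore keep their contribution to the weight.

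Next we show that a maximal set $V$ of $\cP$ is maximal in $\cW'$. Write $V=U'+i'$ with $(i',U')\in\cW$. If $V$ is not maximal in $\cW'$, then $V\subseteq U$ for some pair $(i,U)$ with no partner. Since $\cW$ is closed, it contains $(i,V)$. We have $i\ne i'$ because $i\notin V$, so $(i',U')$ is a partner of $(i,V)$. Thus $V+i\in\cP$, a contradiction.

Assign each maximal pair $(i,U)$ that has a partner to a maximal set $V$ of $\cP$ containing $U+i$. For fixed $V$ and $i$, the sets $U$ that occur form an antichain in $V-i$. Extend each ordering of each of these sets to an ordering of $V-i$ that begins with it. By the antichain property the extensions are distinct, so $\sum|U|!\le(|V|-1)!$. There are $|V|$ choices for $i$, so the pairs assigned to $V$ contribute at most $|V|!$ in all.
\end{proof}

\begin{lemma}\label{lem:agree}
Let $s\ge2$ and let $\cW_1,\dots,\cW_s$ be closed families of $c$-words. If $v_j\in\cW_j'$ for each $j$, then there are $w_j\in\cW_j$ with
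\[
\agr(w_1,\dots,w_s)\subseteq\agr(v_1,\dots,v_s).
\]
\end{lemma}

\begin{proof}
Changing a $*$ to $0$ destroys no agreement, so we may assume that each $v_j$ is the image of a word $w_j\in\cW_j$.

If the positions $p(w_j)$ are not all equal, then none of them lies in $\agr(w_1,\dots,w_s)$, and every agreement survives. If they are all equal and no $w_j$ has a partner, then $z$ becomes $0$ in every word, and again every agreement survives.

In the remaining case all the $p(w_j)$ equal some $p$, and one of the words, say $w_1$, has a partner $w'$. We use $w'$ in place of $w_1$. Suppose $w',w_2,\dots,w_s$ all have the symbol $x\ne*$ in position $i$. Since $w'$ and $w_2$ have $z$ in different positions, $x\ne z$. So $i$ is neither $p$ nor $p(w')$, and $v_j(i)=w_j(i)$ for all $j$. It remains to check that $w_1(i)=x$. If $x>z$, this is part of the definition of a partner. If $x=0$, then $w_1(i)$ is not one of $z,\dots,n$. It is not $*$ either, because $i\notin U(w')+p(w')$. Hence it is $0$.
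\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Apply the operation $\cW\mapsto\cW'$ to $F$ a total of $n$ times. The result is a closed family of $n$-words, and we let $\cD(F)$ consist of their sets $U(w)$. Lemma~\ref{lem:weight} gives (a). A collection of $n$-words agrees precisely outside the union of their sets $U(w)$, so Lemma~\ref{lem:agree} gives (b).
\end{proof}

\section{Fixed Points}\label{sec:fixed}

We now turn the complex back into a family of permutations. Let $\supp(\sigma)$ be the set of points moved by $\sigma$, and let $d(u)$ count the derangements of $u$ points, with $d(0)=1$. From $d(u)=u!\sum_{i\le u}(-1)^i/i!$ we have $d(u)\ge u!/3$ for $u\ne1$. The usual recurrence then gives
\begin{equation}\label{eq:der}
d(u)+d(u+1)=\frac{d(u+2)}{u+1}\ge\frac{u+2}{3}\,u!.
\end{equation}
In particular $d(u)+d(u+1)\ge u!$ for $u\ge1$, and this also holds for $u=0$.

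Let $\cH$ be any collection of subsets of $[n]$. Families $F_1,\dots,F_s$ are \textsl{$\cH$-intersecting} if $\agr(\sigma_1,\dots,\sigma_s)$ contains a member of $\cH$ whenever $\sigma_j\in F_j$ for all $j$. They are \textsl{$\cH$-fixing} if the set of common fixed points of $\sigma_1,\dots,\sigma_s$ always contains a member of $\cH$. The families need not be distinct. The second property implies the first, and it depends only on sets of fixed points.

\begin{corollary}\label{cor:fixed}
To every $F\subseteq S(n)$ one can assign families $F^+\subseteq S(n+1)$ and $F^-\subseteq S(n)$, with
\[
|F|\le|F^+|,\qquad |F|\le3|F^-|+n,
\]
so that the following holds for all $s\ge2$ and all $\cH$. If $F_1,\dots,F_s$ are $\cH$-intersecting, then $F_1^+,\dots,F_s^+$ are $\cH$-fixing, and so are $F_1^-,\dots,F_s^-$.
\end{corollary}

\begin{proof}
Define
\begin{align*}
F^+&=\{\sigma\in S(n+1):\supp(\sigma)\cap[n]\in\cD(F)\},\\
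F^-&=\{\sigma\in S(n):\supp(\sigma)\in\cD(F)\}.
\end{align*}
A set of size $u$ in $\cD(F)$ accounts for $d(u)+d(u+1)$ members of $F^+$ and $d(u)$ members of $F^-$. At most $n$ sets have size one, so the inequalities follow from Theorem~\ref{thm:transfer}(a). The last statement follows from Theorem~\ref{thm:transfer}(b).
\end{proof}

The extra point in $F^+$ cannot be dispensed with. Each of the three even permutations in $S(3)$ agrees somewhere with each of the three odd ones. But any two subsets of $S(3)$ of size three contain a pair of permutations, one from each, with no common fixed point.

\section{Factorial Weights}

In this section we prove a complete intersection theorem for the weights that arise from Theorem~\ref{thm:transfer}. A family of sets is \textsl{$t$-intersecting} if any two members, equal or not, share at least $t$ points. Let $\cK_k$ be the family of those subsets of the ground set that contain at least $t+k$ points of $[t+2k]$. It is a maximal $t$-intersecting family.

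For integers $u\ge0$ and $h$ define
\[
W(u,h)=\int_0^\infty x^u(1+x)^he^{-x}\,dx,\qquad
E(u,h)=\frac{W(u+1,h)}{W(u,h)}.
\]
Then $W(u,0)=u!$ and
\begin{equation}\label{eq:pascal}
W(u,h+1)=W(u,h)+W(u+1,h)=(1+E(u,h))\,W(u,h).
\end{equation}

\begin{lemma}\label{lem:E}
The function $E$ is strictly increasing in each variable. Further:
\begin{enumerate}[(a)]
\item $E(u,h)\ge u+1+h\frac{u+1}{u+2}$ for $h\ge0$;
\item $E(u,h-1)\le u+h+\frac1u$ for $u\ge1$ and $h\ge0$;
\item $E(u,-1)>\max\{u,\frac12\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $W$ is strictly log-convex in each variable. With \eqref{eq:pascal} this gives the first statement. Integration by parts gives $W(u+1,h)=(u+1)W(u,h)+hW(u+1,h-1)$, and so
\[
E(u,h)=u+1+h\,\frac{E(u,h-1)}{1+E(u,h-1)}.
\]
Hence $u+1\le E(u,h)\le u+1+h$ for $h\ge0$. The upper bound is enough for (b) when $h\ge1$, and substituting the lower bound back gives (a). The same formula shows that $E(u,-2)>u-1$ and
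\[
E(u,-1)=u+\frac1{1+E(u,-2)}.
\]
This gives (b) for $h=0$. It also gives (c), since $E(0,-2)<E(0,0)=1$.
\end{proof}

\begin{theorem}\label{thm:ak}
Let $2\le t<n$, and give each $X\subseteq[n]$ the weight $(n-|X|)!$. The largest weight of a $t$-intersecting family is attained by some $\cK_k$ with $t+2k\le n$.
\end{theorem}

\begin{proof}
We will need a spare point. Choose $N\in\{n,n+1\}$ with $N-t$ odd, and give $X\subseteq[N]$ the weight $W(N-|X|,n-N)$. By \eqref{eq:pascal}, for $m\le N$ the sets $X$ with a given trace $Y=X\cap[m]$ have total weight $W(m-|Y|,n-m)$. For $m=n$ this is $(n-|Y|)!$, so it suffices to prove the theorem for families on $[N]$.

Let $\cX$ be a $t$-intersecting family on $[N]$ of largest weight. Shifting preserves the sizes of sets and the $t$-intersecting property~\cite{EKR,Fra}. So we may assume that $\cX$ is \textsl{compressed}: replacing a point of a member by a smaller point outside it gives a member. Also, $\cX$ is closed under taking supersets.

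Let $m$ be least such that membership in $\cX$ depends only on the trace on $[m]$. Put $h=n-m$, and let $\cT$ be the family of traces. It is compressed and $t$-intersecting, and a trace that misses $u$ points of $[m]$ carries weight $W(u,h)$.

\medskip\noindent\textbf{Step 1.} We show that $m=t+2k$ for some integer $k\ge0$.

Let $\cB$ consist of the sets $Y\in\cT$ with $m\in Y$ and $Y-m\notin\cT$. By the choice of $m$ it is not empty. Let $\cB_u$ consist of its members of size $m-u$.

Suppose $Y,Z\in\cT$ both contain $m$ and $|Y\cap Z|=t$. Then both lie in $\cB$. Moreover $Y\cup Z=[m]$, since otherwise we could replace $m$ in $Y$ by a point outside $Y\cup Z$. So $Y\in\cB_u$ and $Z\in\cB_v$ with $u+v=m-t$.

Suppose now that $\cB_u\ne\emptyset$ and that $v=m-t-u$ differs from $u$. By the previous paragraph, the family
\[
(\cT\setminus\cB_v)\cup\{Y-m:Y\in\cB_u\}
\]
is $t$-intersecting. It is no heavier than $\cT$, so $\cB_v\ne\emptyset$ and
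\[
|\cB_u|\,W(u+1,h)\le|\cB_v|\,W(v,h).
\]
Exchanging $u$ and $v$ and multiplying, we get $E(u,h)E(v,h)\le1$. For $h\ge0$ this contradicts Lemma~\ref{lem:E}(a). If $h=-1$, then $u+v=n+1-t$ is odd and so is at least $3$, and we contradict Lemma~\ref{lem:E}(c).

Therefore $\cB=\cB_k$, where $m=t+2k$. By parity $m<N$, and so $h\ge0$. If $k=0$ then $\cX=\cK_0$, so we assume that $k\ge1$.

\medskip\noindent\textbf{Step 2.} We bound $k$.

Some point $i\in[m-1]$ is missed by at least a fraction $k/(m-1)$ of the members of $\cB$. Any two of these members share more than $t$ points. So we may replace $\cB$ by the sets $Y$ and $Y-m$ with $i\notin Y\in\cB$, and keep a $t$-intersecting family. The weight cannot increase, so
\begin{equation}\label{eq:mid}
1+E(k,h)\le\frac{t+2k-1}{k}.
\end{equation}
By Lemma~\ref{lem:E}(a), and since $k(k+1)\ge(k-1)(k+2)$, it follows that
\begin{equation}\label{eq:t}
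t-1\ge k^2+h(k-1).
\end{equation}

\medskip\noindent\textbf{Step 3.} We locate the first failure of symmetry.

If $\cT$ is invariant under all permutations of $[m]$, then $\cX=\cK_k$ and we are done. Otherwise let $\ell<m$ be largest such that $\cT$ is invariant under the permutations of $[\ell]$. Let $\cP$ consist of the sets $Y\in\cT$ such that $\ell+1\notin Y$ and $Y-i+(\ell+1)\notin\cT$ for some, and hence every, $i\in Y\cap[\ell]$. Since $\cT$ is compressed, $\cP\ne\emptyset$.

Let $\cP_a$ consist of the members of $\cP$ with $a$ points in $[\ell]$. Let $\cP_a'$ consist of all sets $Y-i+(\ell+1)$ with $Y\in\cP_a$ and $i\in Y\cap[\ell]$. Call $Y\setminus[\ell+1]$ the \textsl{tail} of $Y$. Each tail that occurs in $\cP_a$ belongs to $\binom\ell a$ members of $\cP_a$ and $\binom\ell{a-1}$ members of $\cP_a'$.

We claim that if $Y'\in\cP_a'$ and $Z\in\cT$ share fewer than $t$ points, then they share exactly $t-1$, and $Z\in\cP_{\ell+t-a}$. Indeed, for each $i\in[\ell]\setminus Y'$ the set $Y=Y'-(\ell+1)+i$ lies in $\cT$. Hence $i\in Z$, $\ell+1\notin Z$ and $|Y\cap Z|=t$. The set $Z-i+(\ell+1)$ meets $Y$ in only $t-1$ points, so $Z\in\cP$. The tails of $Y$ and $Z$ are disjoint, since a common point could be replaced in $Z$ by $\ell+1$. As $Y\cup Z\supseteq[\ell]$, we get $t=a+|Z\cap[\ell]|-\ell$, which proves the claim. Note also that $|Y'\cap Z'|\ge|Y'\cap Z|$ whenever $Z'$ is obtained from $Z\in\cP$ by replacing a point with $\ell+1$.

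Suppose that $\cP_a\ne\emptyset$ and that $b=\ell+t-a$ differs from $a$. Then $(\cT\setminus\cP_b)\cup\cP_a'$ is $t$-intersecting, so the weight of $\cP_b$ is at least $a/(\ell+1-a)$ times that of $\cP_a$. Exchanging $a$ and $b$ and multiplying gives $ab\le(\ell+1-a)(\ell+1-b)$. This says that $a+b\le\ell+1$, which is false as $t\ge2$.

So $\cP=\cP_a$ with $2a=\ell+t$. Put $j=\ell+1-a$. Then $\ell=t+2j-2$ and $1\le j\le k$.

\medskip\noindent\textbf{Step 4.} We use the spare point $m+1$ to find a heavier family.

Delete from $\cX$ the sets that have trace in $\cP$ and miss $m+1$. Add the sets that have trace in $\cP_a'$ and contain $m+1$. By Step~3 the new family is $t$-intersecting.

Consider one tail, and suppose that its traces miss $u$ points of $[m]$. Their weight changes from $\binom\ell aW(u,h)$ to $\binom{\ell+1}aW(u,h-1)$. This is an increase if
\begin{equation}\label{eq:gain}
1+E(u,h-1)<\frac{t+2j-1}{j}.
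\end{equation}
We finish by proving \eqref{eq:gain} for every tail.

Suppose $j<k$. We have $u\le j+(m-\ell-1)=2k-j+1$. By Lemma~\ref{lem:E} and \eqref{eq:t},
\[
E(u,h-1)-1<2k-j+h+\frac1j\le\frac{k^2}{j}+h\le\frac{t-1}{j},
\]
which is \eqref{eq:gain}.

Suppose $j=k$. Then $\ell=m-2$ and $a=t+k-1$. If the empty tail occurred, then $\cX$ would contain $\cK_{k-1}$ and hence equal it, contrary to the choice of $m$. So the only tail is $\{m\}$, and $u=k$. Now \eqref{eq:gain} follows from \eqref{eq:mid}, since $E(k,h-1)<E(k,h)$.
\end{proof}

\section{Finding a Centre}

So far we have needed only the case $s=2$ of Theorem~\ref{thm:transfer}. Taking $s$ large lets us recover the structure of $F$ from that of $\cD(F)$.

Throughout this section $F\subseteq S(n)$ is $t$-intersecting, $|F|\ge M(n,t)$, and
\[
r=n-t\ge3,\qquad k=\lfloor r/2\rfloor,\qquad s=8k+20.
\]
The \textsl{distance} between two words is the number of positions in which they differ. Members of $F$ are at distance at most $r$, and so the union of any two members of $\cD(F)$ has size at most $r$.

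We use three classical facts about a family of $j$-subsets of $[n]$.
\begin{enumerate}[(i)]
\item If it is $b$-intersecting, where $1\le b\le j$ and $n\ge(b+1)(j-b+1)$, then it has at most $\binom{n-b}{j-b}$ members (Wilson~\cite{Wil}). If $b=1$ and $n>2j$, equality forces all its members to share a point~\cite{EKR,Wil}.
\item If it is $1$-intersecting, then its size is at most the number of $(j-1)$-sets contained in its members (Katona~\cite{Kat}).
\item If it has no $s$ pairwise disjoint members and $n\ge sj$, then it has at most $(s-1)\binom{n-1}{j-1}$ members (Frankl~\cite{Fra}).
\end{enumerate}

\begin{lemma}\label{lem:disjoint}
If $n\ge16r^2$, then $\cD(F)$ contains $s$ pairwise disjoint $k$-sets.
\end{lemma}

\begin{proof}
Put $T=k!\binom nk$ if $r$ is even, and $T=(k+2)\,k!\binom nk$ if $r$ is odd. The family $F_k(n,t)$ has at least $d(k)\binom nk$ members in the first case, and at least $(d(k)+d(k+1))\binom{n-1}k$ in the second. By \eqref{eq:der} and the bound preceding it,
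\[
|F|\ge\tfrac13(1-k/n)\,T>0.329\,T.
\]

Let $f_j$ be the number of $j$-sets in $\cD(F)$, and suppose that the lemma fails. By (iii), $f_k\le\frac{sk}{n}\binom nk$. If $r$ is odd, then $f_{k+1}\le f_k$ by (ii). Since $sk\le9r^2/2$,
\[
\sum_{k\le j\le r-k}j!\,f_j\le\frac{sk}{n}\,T\le\frac9{32}\,T.
\]

For $r-k<j\le r$ the $j$-sets in $\cD(F)$ are $(2j-r)$-intersecting, so $f_j\le\binom n{r-j}$ by (i). The quantity $j!\binom n{r-j}$ is at most $T$ when $j=r-k$. Each increase of $j$ by one multiplies it by at most
\[
\frac{k(r-k+1)}{n-k}\le\frac{(r+1)^2}{60r^2}<0.03.
\]
So $\sum_{j>r-k}j!\,f_j<0.031\,T$. Finally,
\[
\sum_{j<k}j!\,f_j\le\frac{T}{n-k-1}<0.008\,T.
\]
Theorem~\ref{thm:transfer}(a) now gives $|F|<0.321\,T$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:centre}
If $n\ge16r^2$, then $F$ is a translate of $F_k(n,t)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:disjoint} and Theorem~\ref{thm:transfer}(b), there are $\sigma_1,\dots,\sigma_s\in F$ and at least $sk$ positions in which they do not all agree. A position is \textsl{private} to $\sigma_i$ if the other $s-1$ permutations agree there and $\sigma_i$ differs from them. Let $p_i$ count these positions, with $p_1\ge\dots\ge p_s$, and put $p=\sum p_i$. Let $y$ count the other positions in which the permutations do not all agree.

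A private position separates $s-1$ pairs of the permutations, and each of the $y$ others separates at least $2(s-2)$ pairs. So
\[
p+y\ge sk,\qquad (s-1)p+2(s-2)y\le(2k+1)\binom s2.
\]
Hence $(s-3)y\le\binom s2$, and $y\le s/2+2$. We have $p_1+p_2\le2k+1$, so $p_i\le k$ for $i\ge2$. The number of $i\ge3$ with $p_i<k$ is therefore at most $sk+1-p\le y+1$. It follows that the set $I=\{i:p_i\ge k\}$ has size at least $s/2-3=4k+7$.

For $i\in I$ choose a set $P_i$ of $k$ positions private to $\sigma_i$. These sets are pairwise disjoint. Let $c_i$ be the word obtained from $\sigma_i$ by giving each position of $P_i$ the value shared there by the other permutations. Any two of the words $c_i$ are at distance at most $r-2k\le1$, so they all agree outside a single position $z$. We consider two cases.

\medskip\noindent\textbf{Case 1.} There is a set $J\subseteq I$ of size $2k+5$ such that the words $c_i$ with $i\in J$ all equal one word $c$. This always happens if $r$ is even.

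Any two positions lie outside some $P_i$ with $i\in J$, so $c$ is a permutation. Translating, we assume that it is the identity. Let $\tau\in F$ move $\delta$ points. Summing the distances from $\tau$ to the $\sigma_i$ with $i\in J$, position by position, gives
\[
|J|k+(|J|-2)\delta\le|J|r.
\]
Since $|J|>2(r-k)+2$, we get $\delta\le r-k$.

If $r$ is even, this says that $F\subseteq F_k(n,t)$, and the two are equal because $|F|\ge M(n,t)$. If $r$ is odd, the supports of size $k+1$ that occur in $F$ form a $1$-intersecting family. By (i),
\[
|F|\le\sum_{u\le k}d(u)\binom nu+d(k+1)\binom{n-1}k=|F_k(n,t)|.
\]
Equality must hold, so these supports share a point and $F$ is a translate of $F_k(n,t)$.

\medskip\noindent\textbf{Case 2.} No word occurs more than $2k+4$ times among the $c_i$.

Then $r=2k+1$, and $z$ lies in none of the sets $P_i$. As in Case~1, the common part of the words $c_i$ outside $z$ has distinct entries, so it extends to a permutation $c$. Let $\tau\in F$ differ from $c$ in $\delta$ positions other than $z$. In position $z$ it agrees with at most $2k+4$ of the $\sigma_i$ with $i\in I$. Summing distances gives
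\[
|I|k+(|I|-2)\delta+|I|-(2k+4)\le|I|(2k+1).
\]
Since $|I|>4k+6$, we get $\delta\le k$. So $F$ is contained in a translate of $F_k(n,t)$, and therefore equals it.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Put $r=n-t$. If $r\le1$, then $|F|\le1$. If $r=2$, any two distinct members of $F$ differ by a transposition and so have opposite parity. Then $|F|\le2$, with equality only for translates of $F_0(n,t)$. The theorem follows in these cases, so we assume that $r\ge3$. Part (b) is now immediate from Lemma~\ref{lem:centre}.

For $t=1$, part (a) follows from the bound $|F|\le(n-1)!$ of Deza and Frankl. Let $t\ge2$. By Theorem~\ref{thm:transfer}(b), the complements of the members of $\cD(F)$ form a $t$-intersecting family of sets. By Theorems~\ref{thm:transfer}(a) and~\ref{thm:ak} there is a $k\le r/2$ such that
\[
|F|\le\sum_{U\in\cD_k}|U|!,\qquad\text{where }
\cD_k=\{U\subseteq[n]:|U\cap[t+2k]|\le k\}.
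\]
Since $u!\le d(u)+d(u+1)$, this sum is at most $|F_k(n+1,t)|\le M(n+1,t)$.

Finally, $|F_k(n,t)|=\sum_{U\in\cD_k}d(|U|)$. The difference $3d(u)-u!$ equals $2$, $-1$ and $1$ for $u=0$, $1$ and $2$, and is non-negative for $u\ge3$. Since $r\ge3$, the sets of size two in $\cD_k$ form a connected graph on the points covered by $\cD_k$. So the number of singletons exceeds the number of pairs by at most one, and
\[
|F|\le\sum_{U\in\cD_k}|U|!\le3|F_k(n,t)|\le3M(n,t).
\]
This completes the proof.\qed

\section{Further Work}

Conjecture~\ref{conj:efp} would reduce to a problem on sets if the weight $u!$ could be replaced by $d(u)$. The example in Section~\ref{sec:fixed} shows that no construction with property (b) of Theorem~\ref{thm:transfer} can do this for every family. A proof for all $n$ along these lines must therefore use the fact that there is only one family, or the assumption $n-t\ge3$.

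Theorem~\ref{thm:transfer} also gives a way to import other results on sets. Let $\mu_p$ be the product measure on subsets of $[n]$ in which each point is present with probability $p$. Let $\cX$ be the family of complements of the members of $\cD(F)$. Writing each factorial as an integral, we get
\[
|F|\le\int_0^\infty(1+x)^n\,\mu_{1/(1+x)}(\cX)\,e^{-x}\,dx.
\]
So bounds on the product measures of $\cH$-intersecting families of sets yield bounds for permutations. It would be useful to know for which $\cH$ a largest $\cH$-intersecting subset of $S(n)$ can be chosen to be $\cH$-fixing.

Our construction relies on each symbol occupying one position, with the positions kept distinct from the symbols. Perfect matchings and uniform partitions have no such description, and we do not know an analogue of Theorem~\ref{thm:transfer} for them.

\end{document}
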